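# The sum-product exponent over the complex numbers is at least 4/3 + 4/431

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite set $A\subset\mathbb C$ satisfies $\max(|A+A|,|AA|)\gg_\varepsilon |A|^{4/3+4/431-\varepsilon}$. The same bound holds with $A/A$ in place of $AA$. This improves the best previous exponent even for sets of real numbers, which was $4/3+1/303$.

## 1. Introduction

Solymosi [So] proved that $\max(|A+A|,|AA|)\gg_\varepsilon|A|^{4/3-\varepsilon}$ for finite $A\subset\mathbb R$. Konyagin and Rudnev [KR, Theorem 1] extended this, and its analogue for $A/A$, to $\mathbb C$. Konyagin and Shkredov [KS] were the first to pass $4/3$ over $\mathbb R$. The most recent exponents over $\mathbb R$, each up to $\varepsilon$, are as follows.

| Source | Exponent |
|---|---|
| Shakan [Sh] | $4/3+5/5277\approx1.33428$ |
| Rudnev and Stevens [RS] | $4/3+2/1167\approx1.33505$ |
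| Bloom [B] | $4/3+2/951\approx1.33544$ |
| Cushman [Cu] | $4/3+10/4407\approx1.33560$ |
| Zhang, Wang and Zeng [ZWZ] | $4/3+1/303\approx1.33663$ |

Over $\mathbb C$, the work of Basit and Lund [BL] gives $4/3+c$ with a small unspecified $c>0$. In the other direction, Bloom, Sawin, Schildkraut and Zhelezov [BSSZ] showed that the true exponent over $\mathbb R$ is less than $2$.

**Theorem.** *Let $A\subset\mathbb C\setminus\{0\}$ be finite, and let $\Pi$ be either $AA$ or $A/A$. For every $\varepsilon>0$,*
$$|A+A|^{742}\,|\Pi|^{551}\gg_\varepsilon |A|^{1736-\varepsilon}.$$
*In particular,*
$$\max(|A+A|,|\Pi|)\gg_\varepsilon|A|^{\frac43+\frac4{431}-\varepsilon},\qquad \tfrac43+\tfrac4{431}\approx1.34261 .$$

This improves both estimates of [KR, Theorem 1], and every exponent above. We make no claim about the variant with $A-A$ in place of $A+A$.

**Method.** Following [So], [KR] and [KS], we add points of $A\times A$ that lie in a bunch of nearby lines through the origin. If $A+A$ is small, these sums must often coincide. The "few sums, many products" principle of Elekes and Ruzsa [ER] then bounds the multiplicative energy of the points on these lines. We add three ingredients.

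1. We apply that principle to the projection of a whole bunch, rather than to three lines at a time. If $L$ measures the slack in Solymosi's inequality, this reduces the loss in the energy bound from $L^8$, as in [RS], to $L^{46/9}$ (Section 4).
2. We deduce that many triple products lie in a set not much larger than $\Pi$ (Section 5). This step draws on the Katz–Koester inclusion [KK] and on the mixed energy estimate in [RS].
3. Earlier proofs finish with a higher-energy lower bound for $|A+A|$. We instead return to the bunches. The information on triple products shows that a linear equation in three elements of a large subset of $A$ has few solutions up to scaling. This limits the number of coinciding sums (Section 6).

## 2. Preliminaries

We use three published results.

* **The Szemerédi–Trotter theorem in $\mathbb C^2$** (Tóth [T], Zahl [Z]). There are $O((NM)^{2/3}+N+M)$ incidences between $N$ points and $M$ complex lines. Hence, for $k\ge2$, there are $O(N^2/k^3+N/k)$ lines containing at least $k$ of the points.
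* **The centerpoint theorem** [M, §1.4]. Given $N$ points of $\mathbb R^2$, there is a point $c$ such that every closed half-plane containing $c$ contains at least $N/3$ of them.
* **The Konyagin–Rudnev energy bound** [KR, proof of Theorem 1]. Let $E(A)=\#\{(a,b,c,d)\in A^4:ab=cd\}$. If $A\subset\mathbb C\setminus\{0\}$ has at least two elements and lies in the sector $|\arg z|\le10^{-3}$, then $E(A)\ll|A+A|^2\log|A|$.

### Standing assumptions

Write
$$n=|A|,\qquad S=|A+A|,\qquad R=|\Pi|,\qquad E=E(A),\qquad \ell=10\log_2n.$$
Fix $c_0>0$. We assume that $n$ is sufficiently large in terms of $c_0$, and that

* **(H1)** $|\arg a|\le\ell^{-2}$ for all $a\in A$;
* **(H2)** $E(A')\ge c_0E$ for all $A'\subset A$ with $|A'|\ge n/2$.

We write $X\lesssim Y$ if $X\le C_1\ell^{C_2}Y$, where $C_1,C_2$ depend only on $c_0$. We shall prove
$$S^{742}R^{551}\gtrsim n^{1736}.\tag{1}$$

This implies the theorem. Indeed, let $A_0\subset\mathbb C\setminus\{0\}$ be any large finite set. After a rotation, it has a subset $A_1$ of size $\gg|A_0|/\log^2|A_0|$ in the sector $|\arg z|\le(10\log_2|A_0|)^{-2}$. Fix a large integer $k$, and choose a nonempty $A\subset A_1$ minimising $E(A)/|A|^k$. Then (H1) holds, and (H2) holds with $c_0=2^{-k}$. Moreover
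$$|A|^{2-k}\le E(A)/|A|^k\le|A_1|^{3-k},$$
so $|A|\ge|A_1|^{1-1/(k-2)}$. Now apply (1), with $k$ large in terms of $\varepsilon$.

### Notation

The *slope* of $p=(a,b)$ is $\lambda(p)=b/a$. For $P\subset A\times A$, let $P_\lambda$ be the set of points of $P$ with slope $\lambda$, and put
$$\mathcal E(P)=\sum_\lambda|P_\lambda|^2.$$
Let $r(h)=|(A\times A)_h|$. Then $r(h)=r(1/h)$ and $E=\sum_hr(h)^2=\mathcal E(A\times A)$.

For $\mu\in\mathbb C$, let $\pi_\mu(a,b)=b-\mu a$. This map is linear, and $\pi_\mu(a,\lambda a)=(\lambda-\mu)a$.

For a finitely supported function $g\ge0$, either on $\mathbb C$ or on $A\times A$ (extended by zero to $\mathbb C^2$), define
$$\|g\|_\times^4=\sum_{h\in\mathbb C^*}\Big(\sum_{p\ne0}g(p)g(hp)\Big)^2.$$
This quantity is monotone in $g$. Take Fourier transforms on the discrete group $\mathbb C^*$. For functions on $\mathbb C$ we have $\|g\|_\times=\|\hat g\|_4$. For functions on $A\times A$, writing $g_\lambda(a)=g(a,\lambda a)$, we have $\|g\|_\times=\|(\sum_\lambda|\hat g_\lambda|^2)^{1/2}\|_4$. Thus the triangle inequality holds in both settings, and in the second one
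$$\|g\|_\times^2\le\sum_\lambda\|g_\lambda\|_\times^2.\tag{2}$$

The symbol $*$ denotes additive convolution. The next lemma is a form of the Elekes–Ruzsa principle; compare [RS, Lemma 3].

**Lemma 1.** *For finite nonempty $X,Y\subset\mathbb C$,*
$$\|1_X*1_Y\|_\times^4\ll|X|^3|Y|^3\log(2|X||Y|).$$
*Consequently, if $f:\mathbb C\to\mathbb Z_{\ge0}$ and $\sum_x f(x)\le n^2$, then*
$$\|f*f\|_\times\lesssim\Big(\sum_x f(x)^{4/3}\Big)^{3/2}.\tag{3}$$

*Proof.* Assume $|X|\le|Y|$. Write $1_X*1_Y=\sum_{x\in X}1_{x+Y}$ and apply Cauchy–Schwarz on the Fourier side. This gives $\|1_X*1_Y\|_\times^4\le|X|^2T$, where $T$ counts the solutions of
$$(x+y_1)(x'+y_2')=(x+y_2)(x'+y_1')\ne0,\qquad x,x'\in X,\quad y_i,y_i'\in Y.$$
In each solution the points $(-x,-x')$, $(y_1,y_1')$, $(y_2,y_2')$ are collinear. The last two coincide in at most $|X|^2|Y|^2$ solutions.

For dyadic $k$ with $2\le k\le|Y|$, consider the lines containing between $k$ and $2k$ points of $Y\times Y$. There are $O(|Y|^4/k^3)$ of them. Let $I_k$ be their number of incidences with $(-X)\times(-X)$. By Szemerédi–Trotter,
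$$k^2I_k\ll|X|^{4/3}|Y|^{8/3}+|X|^2|Y|^2+|Y|^4/k.$$
At most $|Y|^2/(k-1)$ of these lines pass through any given point, so also $k^2I_k\ll k|X|^2|Y|^2$. Use the first bound if $k\ge|Y|/|X|$, and the second otherwise. In both cases $k^2I_k\ll|X||Y|^3$. Summing over $k$ proves the first assertion.

For (3), let $X_j=\{x:2^j\le f(x)<2^{j+1}\}$. Then $2^j|X_j|^{3/4}\le(\sum f^{4/3})^{3/4}$. Apply the first assertion to each pair $X_i,X_j$ and use the triangle inequality. ∎

## 3. Bunches and coinciding sums

For $1\le L\le n^{2/5}$, put
$$m=m(L)=\lceil\ell^4L^{11/9}\rceil.$$
An *$(L,\tau)$-bunch* is a set $P\subset A\times A$ that has between $m/4$ and $m$ slopes, has exactly $\tau$ points of each of these slopes, and satisfies
$$|P+P|\le Lm\tau^2.$$

**Lemma 2.** *Let $\Omega\subset A\times A$ satisfy $\mathcal E(\Omega)\ge n^{5/2}$, and suppose that*
$$\max\big(1,\,4\ell S^2/\mathcal E(\Omega)\big)\le L\le n^{2/5}.$$
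*Then for some $\tau\gtrsim\mathcal E(\Omega)/n^2$, the set $\Omega$ contains $\gtrsim\mathcal E(\Omega)/(m\tau^2)$ $(L,\tau)$-bunches with pairwise disjoint sets of slopes.*

*Proof.* By dyadic pigeonholing there are a positive integer $\tau\le n$ and a set $\Lambda$ of slopes such that $|\Omega_\lambda|\ge\tau$ for $\lambda\in\Lambda$, and $|\Lambda|\tau^2\ge\mathcal E(\Omega)/\ell$. Keep exactly $\tau$ points of each slope in $\Lambda$. Since $|\Lambda|\tau\le n^2$, we have $\tau\gtrsim\mathcal E(\Omega)/n^2$. Also $|\Lambda|\ge n^{1/2}/\ell>m$.

Put $\eta=\ell^{-2}$. We describe how to split a set of $N>m$ slopes, viewed as points of $\mathbb R^2$. Let $c$ be a centerpoint. There are at least $1/(3\eta)$ closed double cones with apex $c$ and half-angle $3\eta$ that are disjoint apart from $c$. One of them contains at most $3\eta N+1\le4\eta N$ of the slopes. Delete these slopes. The axis of this double cone divides the remaining slopes into two parts, each of size between $N/4$ and $2N/3$.

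Suppose that $(a,\lambda a)$ and $(a',\lambda'a')$ are points of $A\times A$ whose slopes lie in the same part. The slope $\sigma$ of their sum satisfies
$$\sigma-c=\frac a{a+a'}(\lambda-c)+\frac{a'}{a+a'}(\lambda'-c).$$
By (H1), both coefficients have argument at most $2\eta$ in absolute value. Hence $\sigma$ lies strictly on the same side of the axis as $\lambda$ and $\lambda'$. The two parts therefore give disjoint sumsets.

Starting from $\Lambda$, split repeatedly until every part has at most $m$ slopes. Every final part has at least $m/4$ slopes. The recursion has depth at most $\ell$, so at most $4\eta\ell|\Lambda|\le|\Lambda|/2$ slopes are deleted. We obtain at least $|\Lambda|/(2m)$ point sets $P$ whose sumsets are disjoint subsets of $(A+A)\times(A+A)$. At least half of them satisfy
$$|P+P|\le4mS^2/|\Lambda|\le Lm\tau^2.\qquad∎$$

**Lemma 3.** *Let $\Gamma$ be a nonempty set of ordered pairs $(p,q)$ of points of $A\times A$ with $\lambda(p)\ne\lambda(q)$. Suppose that all the sums $p+q$ lie in a set $Q$, and that $|\Gamma|\ge8|Q|$. Put*
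$$Y_\mu=\{p+q:(p,q)\in\Gamma,\ \lambda(q)=\mu\}.$$
*Then at least one of the following holds.*

**(a)** *For at least $|\Gamma|/2$ pairs $(p,q)\in\Gamma$, there is a different pair $(p',q')\in\Gamma$ with $p+q=p'+q'$ and $\lambda(q')=\lambda(q)$. For any two such pairs, the slopes $\lambda(p),\lambda(p'),\lambda(q)$ are distinct.*

**(b)** *There are at least $|\Gamma|^2/(8|Q|)$ triples $(p,q,\mu)$ with $(p,q)\in\Gamma$, $\mu\notin\{\lambda(p),\lambda(q)\}$ and $p+q\in Y_\mu$.*

*Proof.* In the situation of (a), $p-p'=q'-q$ is a nonzero vector of slope $\lambda(q)$. This forces $\lambda(p)\ne\lambda(p')$.

Suppose that (a) fails, and let $c(s)=\#\{\mu:s\in Y_\mu\}$. Then
$$N:=\sum_{s\in Q}c(s)\ge|\Gamma|/2\ge4|Q|.$$
Each $s$ is the sum of at least $c(s)$ pairs in $\Gamma$. For each of these pairs, at least $c(s)-2$ values of $\mu$ are admissible in (b). By Cauchy–Schwarz, the number of triples is at least
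$$\sum_sc(s)(c(s)-2)\ge\frac{N^2}{|Q|}-2N\ge\frac{N^2}{2|Q|}\ge\frac{|\Gamma|^2}{8|Q|}.\qquad∎$$

## 4. The multiplicative energy of a bunch

**Proposition 4.** *Every $(L,\tau)$-bunch $P$ has a subset $P'$ with $|P'|\ge|P|/2$ and*
$$\|1_{P'}\|_\times^4\lesssim L^{46/9}|P|^2.$$

*Proof.* Put $\kappa=L^{23/18}(m\tau)^{-1/2}$. It suffices to prove the following.

**Claim.** *Every subset of $P$ of size at least $|P|/2$ supports a nonzero function $g$, with integer values in $[0,n^{O(1)}]$, such that $\|g\|_\times\lesssim\kappa\|g\|_1$.*

Indeed, some nonempty dyadic level set $U$ of such a function satisfies $\|1_U\|_\times\lesssim\kappa|U|$. Remove such sets from $P$ one at a time, until their union $P'$ contains at least half of $P$. The triangle inequality gives $\|1_{P'}\|_\times\lesssim\kappa|P|$. Since $|P|\le m\tau$, the proposition follows.

We now prove the claim. The given subset contains a set $P^*$ with a set $\Lambda$ of at least $m/16$ slopes, and exactly $\lceil\tau/4\rceil$ points of each slope.

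**Step 1: choosing a multiplicity for each projection.** For $\mu\in\Lambda$, define
$$f_\mu(x)=\#\{p\in P^*\setminus P^*_\mu:\pi_\mu(p)=x\}.$$
Then $f_\mu(0)=0$, $f_\mu\le m$ and $\sum_xf_\mu(x)\ge m\tau/100$. For dyadic $w$ with $1\le w\le m$, let
$$I_\mu(w)=\{p\in P^*\setminus P^*_\mu:w\le f_\mu(\pi_\mu(p))<2w\},\qquad\theta_\mu(w)=\frac{|I_\mu(w)|}{m\tau}.$$
Put $\Psi_\mu=\max_w\theta_\mu(w)^3w$. Then $\sum_xf_\mu(x)^{4/3}\lesssim m\tau\Psi_\mu^{1/3}$.

We choose $w_\mu$ as follows, and write $\theta_\mu=\theta_\mu(w_\mu)$.

* If the maximum defining $\Psi_\mu$ is attained at some $w$ with $\theta_\mu(w)\ge L^{-2/9}$, take $w_\mu=w$. Then $\Psi_\mu\le L^{2/9}\theta_\mu^4w_\mu$.
* Otherwise $\Psi_\mu\le L^{-2/3}m\lesssim L^{5/9}$. In this case take $w_\mu$ to maximise $\theta_\mu(w)$, so that $\theta_\mu\ge1/(100\ell)$.

In both cases
$$\theta_\mu\ge\frac{L^{-2/9}}{100\ell},\qquad\Psi_\mu\lesssim L^{5/9}\theta_\mu^4w_\mu.$$
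By pigeonholing, there are $D\subset\Lambda$ with $|D|\ge m/(16\ell^2)$ and numbers $w$ and $\theta\ge L^{-2/9}/(100\ell)$ such that $w_\mu=w$ and $\theta\le\theta_\mu\le2\theta$ for all $\mu\in D$. Write $I_\mu=I_\mu(w)$. By (3),
$$\|f_\mu*f_\mu\|_\times\lesssim(m\tau)^{3/2}L^{5/18}\theta^2w^{1/2}\qquad(\mu\in D).\tag{4}$$

Let $\Gamma=\bigcup_{\mu\in D}I_\mu\times P^*_\mu$. By the choice of $m$,
$$|\Gamma|\ge\frac{\theta m^2\tau^2}{64\ell^2}\ge8Lm\tau^2.$$
So Lemma 3 applies with $Q=P+P$.

**Step 2: alternative (b).** Define
$$G_\mu(p)=1_{I_\mu}(p)\,(f_\mu*f_\mu)(\pi_\mu(p)),\qquad g=\sum_{\mu\in D}G_\mu.$$
Every triple $(p,q,\mu)$ in (b) has $\mu\in D$, $p,q\in P^*\setminus P^*_\mu$ and $\pi_\mu(p)+\pi_\mu(q)\in\pi_\mu(I_\mu)$. Every element of $\pi_\mu(I_\mu)$ has between $w$ and $2w$ preimages in $I_\mu$. The lower bound on the number of preimages gives
$$\|g\|_1\ge\frac{w|\Gamma|^2}{8Lm\tau^2}\gtrsim\frac{w\theta^2m^3\tau^2}L.$$
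The upper bound and the linearity of $\pi_\mu$ give, for every $h\in\mathbb C^*$,
$$\sum_pG_\mu(p)G_\mu(hp)\le2w\sum_{x\ne0}(f_\mu*f_\mu)(x)\,(f_\mu*f_\mu)(hx).$$
Hence $\|G_\mu\|_\times\le(2w)^{1/2}\|f_\mu*f_\mu\|_\times$. By (4) and the triangle inequality,
$$\|g\|_\times\lesssim m\,(m\tau)^{3/2}L^{5/18}\theta^2w\lesssim\kappa\|g\|_1.$$

**Step 3: alternative (a).** Let $g(q)$ be the number of triples $(p,p',q')$ such that $(p,q)$ and $(p',q')$ are related as in (a). Then $\|g\|_1\ge|\Gamma|/2\gtrsim\theta m^2\tau^2$.

Fix $\mu\in D$, and let $A_\mu$ be the set of first coordinates of the points of $P^*_\mu$. Consider a solution with $\lambda(q)=\mu$, $p=(a,\lambda a)$ and $\lambda(p')=\lambda'$. The equation $\pi_\mu(p')=\pi_\mu(p)$ determines $p'$ from $p$ and $\lambda'$. It also shows that $q-q'=p'-p$ has first coordinate $a(\lambda-\lambda')/(\lambda'-\mu)$. So the function $g_\mu(x)=g(x,\mu x)$ satisfies
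$$g_\mu\le\sum_{\substack{\lambda,\lambda'\in\Lambda\setminus\{\mu\}\\ \lambda\ne\lambda'}}1_{X_{\lambda,\lambda'}}*1_{A_\mu},\qquad X_{\lambda,\lambda'}=\frac{\lambda-\lambda'}{\lambda'-\mu}\,\{a:(a,\lambda a)\in I_\mu\}.$$
There are at most $m^2$ sets $X_{\lambda,\lambda'}$, and their sizes add up to at most $m|I_\mu|\le2\theta m^2\tau$. Lemma 1 and Hölder's inequality give $\|g_\mu\|_\times\lesssim m^2(\theta\tau^2)^{3/4}$. By (2),
$$\|g\|_\times\lesssim m^{5/2}\theta^{3/4}\tau^{3/2}\lesssim m\theta^{-1/4}(m\tau)^{-1/2}\|g\|_1.$$
Finally, $m\theta^{-1/4}\lesssim L^{11/9+1/18}=L^{23/18}$. This proves the claim. ∎

## 5. Triple products

Put
$$\Delta=\frac{S^2R}{n^4},\qquad V=\frac{ER}{n^4}.$$
Cauchy–Schwarz and the Konyagin–Rudnev energy bound give $1\le V\lesssim\Delta$. Our goal (1) is equivalent to
$$\Delta^{371}R^{180}\gtrsim n^{252}.\tag{5}$$
We may therefore assume from now on that $\Delta^{371}R^{180}\le n^{252}$. Since $R\ge n$ and $\Delta\gtrsim1$, this implies
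$$\Delta\le n^{72/371},\qquad\Delta R\lesssim n^{7/5}.\tag{6}$$
These bounds serve only to verify the hypotheses of Lemma 2.

**Proposition 5.** *There are finite sets $A'\subset A$, $B\subset\Pi$ and $C\subset\mathbb C^*$ with*
$$|A'|\ge n/2,\qquad|B|\gtrsim n,\qquad|C|\lesssim W|B|,\qquad\text{where }W=\frac{R^2E^{1/2}(\Delta V)^{23/9}}{n^4},$$
*such that each $a\in A'$ satisfies $ay\in C$ for at least $3|B|/4$ elements $y\in B$.*

*Proof.* Put
$$\xi=\frac1{64\ell},\qquad E_1=\frac{\xi^4n^8}{R^2E},\qquad L_1=\max\Big(1,\frac{4\ell S^2}{E_1}\Big).$$
By (6), we have $E>E_1\gtrsim n^{13/5}$ and $L_1\lesssim\Delta V\lesssim n^{144/371}$. As $144/371<2/5$, Lemma 2 applies with $L=L_1$ to every $\Omega$ with $\mathcal E(\Omega)\ge E_1$.

**Step 1: a partition.** We construct a partition $A\times A=\Omega^0\cup\Omega^1\cup\dots\cup\Omega^t$, with $1\le t\lesssim1$ and $\mathcal E(\Omega^0)<E_1$, such that
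$$\sum_{h:\,hp\in\Omega^i}r(h)\le H\qquad(i\ge1,\ p\in\Omega^i),\tag{7}$$
where $H\lesssim E^{1/2}L_1^{23/9}$.

Let $\Omega$ be the set of points not yet assigned, and suppose that $\mathcal E(\Omega)\ge E_1$. Apply Lemma 2, and then apply Proposition 4 to each bunch. By Cauchy–Schwarz, each resulting set $P'$ satisfies
$$\sum_{p\in P'}\ \sum_{h:\,hp\in P'}r(h)\le E^{1/2}\|1_{P'}\|_\times^2\lesssim E^{1/2}L_1^{23/9}|P'|.$$
Keep those $p\in P'$ for which the inner sum is at most twice its average. At least half of $P'$ is kept. Let the next part $\Omega^i$ consist of the points kept from all the bunches.

Different bunches have different slopes, so (7) holds. Each bunch contributes $\gg m\tau$ points on at most $m$ slopes, so $\mathcal E(\Omega^i)\gtrsim\mathcal E(\Omega)$. Since $\mathcal E(\Omega\setminus\Omega^i)\le\mathcal E(\Omega)-\mathcal E(\Omega^i)$ and $E\le n^3$, the process stops after $\lesssim1$ steps.

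**Step 2: a random refactorisation.** Let $A^*=A$ if $\Pi=AA$, and $A^*=\{1/a:a\in A\}$ if $\Pi=A/A$. Thus $\Pi=AA^*$. Write
$$\rho(y)=\#\{(x,v)\in A\times A^*:xv=y\}.$$
Choose $a,x\in A$ and $v\in A^*$ independently and uniformly. Then choose $(b,d)\in A\times A^*$ uniformly among the $\rho(av)$ solutions of $bd=av$. Put $y=xv$ and $z=b/a=v/d$. We always have
$$ay/b=xd\in\Pi.\tag{8}$$

Define $p(z,v)=(v/z,v)$ in the product case, and $p(z,v)=(1/v,z/v)$ in the ratio case. For our random variables, $p(z,v)$ is a point of $A\times A$ of slope $z$. Note that $p(z,v')=(v'/v)^{\pm1}p(z,v)$, with the sign depending only on the case. For $i\ge1$, let
$$k_i(z,y)=\#\{(x',v')\in A\times A^*:x'v'=y,\ p(z,v')\in\Omega^i\}.$$
Put $\rho_0=\xi n^2/R$ and $k_0=H/(\xi n)$. Each of the following three *bad events* has probability at most $\xi$.

1. *$\rho(av)<\rho_0$.* This has probability at most $R\rho_0/n^2=\xi$.

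2. *$\rho(av)\ge\rho_0$ and $p(z,v)\in\Omega^0$.* Each such triple $(a,b,v)$ has probability at most $1/(n^2\rho_0)$. The number of such triples is at most
$$\sum_zr(z)\,|\Omega^0_z|\le(EE_1)^{1/2}=\xi n^2\rho_0.$$

3. *For some $i\ge1$, we have $p(z,v)\in\Omega^i$ and $k_i(z,y)>k_0$.* Condition on $(a,b,v)$, which fixes $i$. The variable $x$ is still uniform, so by (7) the conditional expectation of $k_i(z,xv)$ is
$$\frac1n\sum_{v'\in A^*:\ p(z,v')\in\Omega^i}r(v/v')\le\frac Hn.$$
Markov's inequality gives the required bound.

**Step 3: the sets $B$, $C$ and $A'$.** By dyadic pigeonholing, there is $\beta$ with $1\le\beta\le n$ such that $B=\{y:\beta\le\rho(y)<2\beta\}$ satisfies $2\beta|B|\ge n^2/\ell$. In particular $|B|\gtrsim n$. Put
$$\gamma=\frac{\xi n^2\rho_0}{|B|\,t\,k_0},\qquad C=\big\{u\in\mathbb C^*:\#\{b\in A:u/b\in\Pi\}\ge\gamma\big\}.$$
Counting pairs in $A\times\Pi$ gives
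$$|C|\le\frac{nR}\gamma=\frac{R^2tH}{\xi^3n^4}\,|B|\lesssim W|B|.$$

Consider the outcomes in which $y\in B$, $ay\notin C$ and no bad event occurs. There are at most $n|B|$ choices of $(a,y)$. Given these, (8) leaves fewer than $\gamma$ choices of $b$. Given also $b$, and hence $z$, there are at most $tk_0$ choices of $(x,v)$. Each such outcome has probability at most $1/(n^3\rho_0)$. Their total probability is therefore at most
$$\frac{n|B|\gamma\,tk_0}{n^3\rho_0}=\xi.$$
Adding the bad events, we obtain $\mathbb P(y\in B,\ ay\notin C)\le4\xi$.

Each pair $(a,y)\in A\times B$ occurs with probability at least $\beta/n^3$. So the number of these pairs with $ay\notin C$ is at most
$$4\xi n^3/\beta\le8\xi\ell\,n|B|=n|B|/8.$$
Hence at most $n/2$ elements $a$ belong to more than $|B|/4$ such pairs. Let $A'$ consist of the other elements of $A$. ∎

## 6. Proof of the theorem

Fix $A',B,C$ as in Proposition 5, and put
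$$N_0=\frac{|C|^{8/3}}{|B|^2}\lesssim R^{2/3}W^{8/3}.\tag{9}$$
The next lemma is an incidence argument in the style of Elekes [El].

**Lemma 6.** *Let $\alpha_1,\alpha_2\in\mathbb C^*$, and let $T\subset\mathbb C^*$ satisfy $1\le|T|\le|C|^2$. Then the set*
$$U=\{a_2/a_1:a_1,a_2\in A',\ \alpha_1a_1+\alpha_2a_2\in TA'\}$$
*has size $O(|T|^{2/3}N_0)$.*

*Proof.* For each $u\in U$, fix one solution of $\alpha_1a_1+\alpha_2a_2=\alpha_3a_3$ with $a_i\in A'$, $\alpha_3\in T$ and $a_2/a_1=u$. At least $|B|/2$ elements $y\in B$ satisfy $a_1y,a_2y\in C$. Likewise, at least $|B|/2$ elements $y'\in B$ satisfy $a_1y',a_3y'\in C$.

For such $y$ and $y'$, the point $(X,Y)=(a_2y,\alpha_3a_3y')\in C\times TC$ lies on the line
$$\alpha_1+\alpha_2X/c=Y/c',\qquad\text{where }(c,c')=(a_1y,a_1y')\in C\times C.$$
Distinct pairs $(c,c')$ give distinct lines. The incidence determines $u=X/c$, hence $a_1$, and hence $y$ and $y'$. By Szemerédi–Trotter,
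$$|U||B|^2\ll(|T||C|^4)^{2/3}+|T||C|^2\ll|T|^{2/3}|C|^{8/3}.\qquad∎$$

We now apply Lemma 2 to $A'\times A'$, with
$$L=\max\Big(1,\frac{4\ell S^2}{c_0E}\Big)\lesssim\frac\Delta V.$$
Its hypotheses hold by (6), because (H2) gives $\mathcal E(A'\times A')\ge c_0E\gtrsim n^{13/5}$. We obtain an $(L,\tau)$-bunch $P\subset A'\times A'$ with
$$\tau\gtrsim E/n^2=Vn^2/R.\tag{10}$$
Let $P'\subset P$ be given by Proposition 4. Then
$$\sum_{p,q\in P'}\#\{h:hp,hq\in P'\}=\|1_{P'}\|_\times^4\lesssim L^{46/9}|P'|^2.$$
Let $Z\lesssim L^{46/9}$ be four times the average value of the summand. Let $\Gamma$ be the set of pairs $(p,q)\in P'\times P'$ with different slopes for which the summand is at most $Z$. At most $\tau|P'|\le|P'|^2/4$ pairs have equal slopes, so
$$|\Gamma|\ge|P'|^2/2\ge m^2\tau^2/128\ge8|P+P|.$$

Fix three distinct slopes $\lambda_1,\lambda_2,\mu$ of $P$, and a nonempty set $\Sigma$ of slopes of $P$ with $\mu\notin\Sigma$. We claim that
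$$\#\Big\{(p,q)\in\Gamma:\ \lambda(p)=\lambda_1,\ \lambda(q)=\lambda_2,\ \pi_\mu(p+q)\in\bigcup_{\lambda\in\Sigma}\pi_\mu(P_\lambda)\Big\}\ll Z|\Sigma|^{2/3}N_0.\tag{11}$$
Indeed, write $p=(a_1,\lambda_1a_1)$ and $q=(a_2,\lambda_2a_2)$. Then
$$(\lambda_1-\mu)a_1+(\lambda_2-\mu)a_2\in(\Sigma-\mu)A'.$$
Since $|C|\ge3|B|/4\gtrsim n$, we have $|\Sigma|\le m\le|C|^2$. Lemma 6 therefore leaves $O(|\Sigma|^{2/3}N_0)$ values of $a_2/a_1$. Pairs with the same value of $a_2/a_1$ are scalar multiples of one another, so each value arises from at most $Z$ pairs of $\Gamma$. This proves (11).

Apply Lemma 3 to $\Gamma$, with $Q=P+P$.

* In alternative (a), take $\mu=\lambda(p')$. Then $\pi_\mu(p+q)=\pi_\mu(q')$, so (11) applies with $\Sigma=\{\lambda_2\}$. Summing over $\lambda_1,\lambda_2,\mu$ gives $m^2\tau^2\ll m^3ZN_0$.
* In alternative (b), apply (11) with $\Sigma$ the set of all slopes of $P$ other than $\mu$. Summing over $\lambda_1,\lambda_2,\mu$ gives $m^3\tau^2/L\ll m^3Zm^{2/3}N_0$.

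In either case,
$$\tau^2\ll(m+Lm^{2/3})ZN_0\lesssim L^{49/27+46/9}N_0=L^{187/27}N_0.$$
Now substitute (9), (10), $L\lesssim\Delta/V$ and $W=R^{3/2}n^{-2}V^{1/2}(\Delta V)^{23/9}$. This gives
$$\frac{V^2n^4}{R^2}\lesssim\Big(\frac\Delta V\Big)^{187/27}R^{14/3}\,n^{-16/3}\,V^{4/3}(\Delta V)^{184/27},$$
that is,
$$V^{7/9}n^{28/3}\lesssim\Delta^{371/27}R^{20/3}.$$
Since $V\ge1$, raising this to the 27th power proves (5), and hence (1). The second assertion of the theorem follows because $1736/(742+551)=4/3+4/431$. ∎
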